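\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Rl}{\mathbb R}
\newcommand{\Cl}{\mathbb C}
\newcommand{\Zl}{\mathbb Z}
\newcommand{\Hil}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\SF}{\mathcal S}
\newcommand{\XX}{\mathcal X}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\AAA}{\mathfrak A}
\newcommand{\TT}{\mathbf T}
\newcommand{\te}{\theta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\zd}{z^\dagger}
\newcommand{\tr}{\operatorname{tr}}
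\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Local fields in integrable gauge theories]{Existence and absence of local fields in integrable global gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lechner and Sch\"utzenhofer associated a wedge-local model with every matrix-valued factorizing S-matrix without bound states. They showed that it solves the inverse scattering problem if the vacuum is cyclic for a double cone algebra. We determine exactly when this hypothesis holds. It is equivalent to modular nuclearity at some distance, and also to the condition that the phase of $\det S(\theta)$ is $O(e^\theta)$. No regularity, diagonal form or condition on $S(0)$ is assumed. For every S-matrix we also compute the subspace which the local algebras generate from the vacuum. This decides whether the algebras of large double cones are cyclic, non-trivial but not cyclic, or trivial, and all three cases occur.
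\end{abstract}

\maketitle

\section{Introduction}

The interaction in an integrable quantum field theory on two-dimensional Minkowski space is encoded in its two-particle S-matrix, and it is natural to try to build the theory from this function. The form factor program \cite{Sm} does so by series expansions of correlation functions. The operator-algebraic approach \cite{Sch,L03,BL} starts from fields localized in wedges, and obtains the algebra of a double cone as the intersection of two wedge algebras. Its main difficulty is to find out how large this intersection is.

Lechner and Sch\"utzenhofer \cite{LS} constructed the wedge algebras for finitely many massive particle species with a global gauge group, for all S-matrices in a class $\SF$ recalled below. According to their main theorem, the model is asymptotically complete and has the prescribed S-matrix, provided that the vacuum is cyclic for some double cone algebra. They listed three scenarios for such an algebra: 1) the vacuum is cyclic, 2) the algebra is non-trivial but the vacuum is not cyclic, 3) the algebra is trivial. They asked which $S\in\SF$ lead to a local theory.

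Several sufficient conditions are known, mostly based on modular nuclearity \cite{BDL,BL}. They cover the free and Ising models \cite{BL,L05} and certain models obtained by twisting tensor products \cite{T}. For double cones above a minimal size they cover scalar S-matrices with $S(0)=-1$ which are regular, that is, bounded and analytic on an enlarged strip \cite{L08}, see also \cite{AL}. The closest earlier work is that of Alazzawi and Lechner \cite{AL}. They proved nuclearity at large distances for regular matrix-valued $S$ with an additional intertwiner property, which they verified for a family of diagonal S-matrices and conjectured for the $O(N)$ $\sigma$-models. For $T\bar T$-type phases, which are not regular, the existence of local observables is described as open in \cite{TT}. Trivial or small relative commutants have been found in other settings \cite{LTU,LSc,CL}.

In this article we settle the question for the whole class $\SF$. Write $\det S(\te)=\det S(0)\,e^{i\delta(\te)}$. We prove that the vacuum is cyclic for some double cone algebra if and only if
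\begin{equation}\label{eq:growth}
 \delta(\te)=O(e^{\te}),\qquad \te\to+\infty ,
\end{equation}
that is, if and only if the total phase shift grows at most like the squared center of mass energy. When \eqref{eq:growth} fails, the particle species split into a tame and a wild part. The local states are then exactly those states of tame particles through which the wild particles pass without scattering.

We proceed as follows. Section~2 contains the setting and the precise statements. Section~3 describes wedge-local operators by their normal-ordered expansions, adapting \cite{BC13,BC15,AL}. In Section~4 we derive modular nuclearity from \eqref{eq:growth}, by sampling wave functions at the solutions of auxiliary scalar Bethe equations. This uses ideas from \cite{YY,Cla}, and the forest expansion of the Gaudin determinant as in \cite{KSV}. In Section~5 we show that a violation of \eqref{eq:growth} produces a very large number of almost stable many-particle resonances, and that these restrict the local operators. Section~6 completes the proofs, and Section~7 gives examples.

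\section{Two-particle S-matrices and their phase shifts}

We recall the setting of \cite{LS}. The single particle space is $\Hil_1=L^2(\Rl,d\te)\ot\K$, with $D=\dim\K<\infty$. The space $\K$ carries a representation of the gauge group, a mass matrix with eigenvalues $m_\alpha\ge1$ (a choice of units), and a charge conjugation $(\Gamma v)^\alpha=\overline{v^{\bar\alpha}}$ commuting with both. The class $\SF$ consists of the bounded continuous functions $S$ from the strip $0\le\im\zeta\le\pi$ to $\mathcal B(\K\ot\K)$ which are analytic in the interior, gauge invariant, and satisfy for real arguments
\begin{gather*}
 S(\te)^*=S(\te)^{-1}=S(-\te),\qquad
 S_1(\te)S_2(\te+\te')S_1(\te')=S_2(\te')S_1(\te+\te')S_2(\te),\\
 S^{\alpha\beta}_{\gamma\delta}(\te)=S^{\bar\delta\bar\gamma}_{\bar\beta\bar\alpha}(\te),\qquad
 S^{\alpha\beta}_{\gamma\delta}(i\pi-\te)=S^{\bar\gamma\alpha}_{\delta\bar\beta}(\te),\qquad
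 S^{\alpha\beta}_{\gamma\delta}=0\ \text{ unless }m_\alpha=m_\delta,\ m_\beta=m_\gamma .
\end{gather*}
Here $S_j$ acts on the tensor factors $j,j+1$. These relations imply
\begin{equation}\label{eq:cross}
 S^{\bar\alpha\mu}_{\nu\bar\gamma}(\te+i\pi)=\overline{S^{\alpha\nu}_{\mu\gamma}(\te)} .
\end{equation}
By reflection, $S$ is meromorphic for $|\im\zeta|<\pi$ and analytic at each real point.

The operators $(T_j\Psi)(\te_1,\dots,\te_n)=S_j(\te_{j+1}-\te_j)\Psi(\dots,\te_{j+1},\te_j,\dots)$ generate a unitary representation $D_n$ of the permutation group on $\Hil_1^{\ot n}$. Let $P_n$, or just $P$, project onto the invariant subspace $\Hil_n$. Let $\Hil=\bigoplus_n\Hil_n$, with vacuum $\Om$ and finite particle subspace $\DD$. We write $\TT=\TT_{n,l}$ for the representative of the permutation which moves the last $l$ of $n+l$ variables to the front, preserving the order within both blocks. The translations $U(x)$ multiply by $\exp i\sum_jm_{\alpha_j}(x_0\cosh\te_j-x_1\sinh\te_j)$, and $H$ is the Hamiltonian. The TCP operator $J$ applies $\Gamma$ to all factors and reverses their order. The positive operator $\La$ is defined on each $\Hil_1^{\ot n}$ by
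\[
 (\La^t\Psi)(\te_1,\dots,\te_n)=\Psi(\te_1+i\pi t,\dots,\te_n+i\pi t).
\]
It commutes with $D_n$, and $J\La J=\La^{-1}$. A multiplier which is bounded and analytic on the relevant strip preserves the domain of such a complex shift, and is shifted along with it.

For $\Psi\in\Hil_n$ put $\zd(h)\Psi=\sqrt{n+1}\,P(h\ot\Psi)$ and $\zd(h)'\Psi=\sqrt{n+1}\,P(\Psi\ot h)$, with adjoints $z(h)$, $z(h)'$. Let $f^\pm$ be the mass shell restrictions of the Fourier transform of a test function $f$. The fields $\phi(f)=\zd(f^+)+z(Jf^-)$ and $\phi'(f)=\zd(f^+)'+z(Jf^-)'$ generate the von Neumann algebras $\F(W)$ of left and right wedges, respectively. For a double cone $O=(W_L+x)\cap(W_R+y)$ one sets $\F(O)=\F(W_L+x)\cap\F(W_R+y)$.

We use the following facts from \cite[Sec.~3, 4]{LS} and \cite{AL}. The net is covariant under $U$, the boosts and $J$. The vacuum is cyclic and separating for $\F(W)$, and $\F(W)'=\F(W')$. The vectors in $\DD$ are entire analytic for the fields. The modular operator of $(\F(W_R),\Om)$ is $\La^{-2}$, so the map in the modular nuclearity condition is
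\[
 \Xi(x):\F(W_R)\to\Hil,\qquad \Xi(x)A=\La^{-1/2}U(x)A\Om,\qquad x\in W_R .
\]

To state our results we decompose $\K$. Let $\mathsf F$ be the tensor flip and $R(\te)=S(\te)\mathsf F$. Let $\AAA\subset\mathcal B(\K)$ be the smallest unital $*$-algebra with $R(\te)\in\AAA\ot\mathcal B(\K)$ for all real $\te$. Since $\mathsf FR(\te)\mathsf F=R(-\te)^*$, we have $R(\te)\in\AAA\ot\AAA$. Moreover $\Gamma\AAA\Gamma=\AAA$, and the mass matrix commutes with $\AAA$. The minimal central projections $p_a$ of $\AAA$ split $\K$ into \emph{blocks} $\K_a$, and $\Gamma\K_a=\K_{\bar a}$ is again a block. We denote the restriction of $R$ to $\K_a\ot\K_b$ by $R_{ab}$. Equation \eqref{eq:cross} says that
\begin{equation}\label{eq:crossR}
 R(\te)=\sum_iA_i\ot B_i\quad\Longrightarrow\quad R(\te+i\pi)=\sum_i\Gamma A_i\Gamma\ot B_i^* .
\end{equation}

\begin{lemma}\label{lem:det}
Let $\K'\subset\K$ be a non-zero subspace such that $\K'\ot\K_b$ is invariant under all $R(\te)$, and let $d$ be the determinant of the restriction. Then $|d|\le1$ on the strip. If $d$ is constant, so is the restriction.
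\end{lemma}
\begin{proof}
By unitarity and \eqref{eq:crossR}, the normalized Hilbert--Schmidt norm of the restriction is $1$ on both boundary lines, hence at most $1$ inside. It dominates $|d|^{1/\dim(\K'\ot\K_b)}$. If $d$ is constant, this norm is identically $1$, and an analytic Hilbert space valued function of constant norm is constant.
\end{proof}

Write $\det R_{ab}(\te)=\det R_{ab}(0)e^{i\delta_{ab}(\te)}$, with $\delta_{ab}$ continuous and $\delta_{ab}(0)=0$. By the lemma each $\delta_{ab}$ is non-decreasing. Their sum is the odd function $\delta$ in \eqref{eq:growth}.

\begin{definition}
Two blocks $a,b$ \emph{interact} if $R_{ab}$ is not constant. A connected component of this symmetric relation is \emph{wild} if it contains blocks $a,b$ for which $\delta_{ab}(\te)$ is not $O(e^\te)$ as $\te\to+\infty$. We denote the sum of the blocks in wild components by $\K_{\rm w}$, and its orthogonal complement by $\K_{\rm t}$.

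A vector $\xi\in\Hil$ is \emph{transparent} to a sum of blocks $\K'$ if $\TT(h\ot\xi_l)=\xi_l\ot h$ for all $l$ and all $h\in L^2(\Rl)\ot\K'$. The space of vectors transparent to $\K_{\rm w}$ is denoted $\Hil_{\rm loc}$.
\end{definition}

By \eqref{eq:crossR}, $a$ and $\bar a$ interact with the same blocks, so $\K_{\rm w}$ and $\K_{\rm t}$ are $\Gamma$-invariant. They are gauge invariant because the gauge group normalizes $\AAA$ and commutes with $R$. Condition \eqref{eq:growth} is equivalent to $\K_{\rm w}=0$. Explicitly, transparency means that for almost all $\eta\in\Rl^l$, all $\te\in\Rl$ and all $e\in\K'$,
\begin{equation}\label{eq:transp}
 R_{l,l+1}(\te-\eta_l)\cdots R_{1,l+1}(\te-\eta_1)\,\big(\xi_l(\eta)\ot e\big)=\xi_l(\eta)\ot e ,
\end{equation}
where numerical subscripts on $R$ indicate tensor factors. The transparent vectors form a closed Poincar\'e invariant subspace.

\begin{theorem}\label{thm:main}
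For $S\in\SF$ the following are equivalent:
\begin{enumerate}
\item[i)] $\delta(\te)=O(e^\te)$ as $\te\to+\infty$.
\item[ii)] $\Xi(x)$ is nuclear for some $x\in W_R$.
\item[iii)] $\Om$ is cyclic for $\F(O)$ for some double cone $O$.
\end{enumerate}
If they hold, the model is asymptotically complete and its scattering operator is the factorizing S-matrix given by $S$.
\end{theorem}

\begin{theorem}\label{thm:loc}
Let $S\in\SF$. Then $\overline{\F(O)\Om}\subset\Hil_{\rm loc}$ for every double cone $O$, with equality if the proper diameter of $O$ is large enough. Moreover:
\begin{enumerate}
\item[1)] If $\K_{\rm w}=0$, then $\Hil_{\rm loc}=\Hil$.
\item[2)] If $\K_{\rm w}\ne0$ and $\K_{\rm t}\neq0$, then $\Cl\Om\ne\Hil_{\rm loc}\ne\Hil$.
\item[3)] If $\K_{\rm t}=0$, then $\Hil_{\rm loc}=\Cl\Om$, and $\F(O)=\Cl1$ for every double cone.
\end{enumerate}
\end{theorem}

Throughout, $C$ denotes constants which may change from line to line. They do not depend on the particle number $n$, or on the parameters $R$ and $\Theta$ introduced later.

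\section{Normal-ordered expansions of wedge-local operators}

For a bounded operator $X:\Hil_l\to\Hil_j$, extended to $\Hil_1^{\ot l}$ by $X=XP_l$, the normal-ordered monomial with kernel $X$ is
\[
 L(X)\Psi=c_{j,l,r}\,P(X\ot1_r)\Psi,\qquad \Psi\in\Hil_{l+r},\qquad c_{j,l,r}=\frac{\sqrt{(j+r)!\,(l+r)!}}{j!\,l!\,r!},
\]
and $L(X)=0$ on states with fewer than $l$ particles. Every bounded operator $A$, with blocks $A_{j,l}:\Hil_l\to\Hil_j$, is a sum $\sum L(X_{j,l})$ in the sense of forms on $\DD$. Indeed, $A_{j,l}/\sqrt{j!\,l!}$ has to arise from $X_{j,l}/(j!\,l!)$ by exponentiating the map $X\mapsto P(X\ot1)P$. Inverting the exponential gives
\[
 X_{j,l}=j!\,l!\sum_r\frac{(-1)^r\,P(A_{j-r,l-r}\ot1_r)P}{r!\sqrt{(j-r)!\,(l-r)!}} .
\]
The Cauchy--Schwarz inequality then yields
\begin{equation}\label{eq:Xbound}
 \|X_{j,l}\|\le\sqrt{j!\,l!}\,\sum_r\tbinom jr^{1/2}\tbinom lr^{1/2}\|A\|\le\sqrt{(j+l)!}\;2^{(j+l)/2}\|A\| .
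\end{equation}
Note also that $X_{n,0}=\sqrt{n!}\,(A\Om)_n$.

\begin{lemma}\label{lem:wick}
A form $\sum L(X_{j,l})$ with bounded kernels commutes weakly on $\DD$ with all $\phi'(f)$, $\operatorname{supp}f\subset W_R$, if and only if for all $j,l$
\begin{equation}\label{eq:wick}
 \langle v,X_{j,l}w\rangle=\langle v\ot\La Jw,\,X_{j+l,0}\rangle,\qquad v\in\Hil_1^{\ot j},\quad w\in\Hil_1^{\ot l}\cap\dom\La^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
These fields have the form $\zd(h)'+z(\La Jh)'$, where $h=f^+$ runs through a dense boost invariant subspace of $\dom\La^{-1}$, hence through a core. We use $P_{m+1}=\frac1{m+1}\sum_{i=1}^{m+1}T_i\cdots T_m(P_m\ot1)$ in $L(X_{j,l+1})\zd(h)'\Psi$, $\Psi\in\Hil_{l+r}$. The terms with $i>l+1$ add up to $\zd(h)'L(X_{j,l+1})\Psi$, and the other $l+1$ terms are all equal. Together with the adjoint identity, this shows that the commutator with the field has the blocks $\sum_rc_{j-r,l-r,r}PY_{j-r,l-r,r}(h)$, where
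\[
 Y_{j,l,r}(h)\Psi=(X_{j,l+1}\ot1_r)T_{l+1}\cdots T_{l+r}(\Psi\ot h)-\langle\La Jh|_{\rm last}\,T_{j+r}\cdots T_{j+1}(X_{j+1,l}\ot1_r)\Psi .
\]
For $\eta\in\Rl^r$ and multi-indices $\mu,\nu$ put
\[
 h_{\mu\nu}^\alpha(\te)=\sum_\gamma\big[S_1(\eta_1-\te)\cdots S_r(\eta_r-\te)\big]^{\alpha\mu}_{\nu\gamma}\,h^\gamma(\te).
\]
Then $h_{\mu\nu}\in\dom\La^{-1}$, and \eqref{eq:cross}, applied to each factor, gives $\La J(h_{\mu\nu})=(\La Jh)_{\nu\mu}$. Therefore $Y_{j,l,r}(h)$ acts on the last $r$ variables $\eta$ by multiplication with the matrix with entries $Y_{j,l,0}(h_{\mu\nu})$. So if $Y_{j,l,0}$ vanishes for all $h$, then so does $Y_{j,l,r}$.

By induction on $j+l$, the commutators vanish if and only if all $Y_{j,l,0}$ vanish. This means $\langle v,X_{j,l+1}(w\ot h)\rangle=\langle v\ot\La Jh,X_{j+1,l}w\rangle$, which is equivalent to \eqref{eq:wick} by iteration.
\end{proof}

Let $\XX_n$ be the space of those $\xi\in\Hil_n$ for which
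\[
 \|\xi\|_\XX=\max_{j+l=n}\ \sup\big\{|\langle v\ot\La w,\xi\rangle|:\ v\in\Hil_1^{\ot j},\ w\in\Hil_1^{\ot l}\cap\dom\La,\ \|v\|,\|w\|\le1\big\}
\]
is finite. The extreme cases $l=0,n$ are $\|\xi\|$ and $\|\La\xi\|$. By \eqref{eq:Xbound} and the lemma,
\begin{equation}\label{eq:Xnorm}
 \|(A\Om)_n\|_\XX\le2^{n/2}\|A\|,\qquad A\in\F(W_L).
\end{equation}

Conversely, for $u\in\XX_n$ define $X_{j,l}$, $j+l=n$, by \eqref{eq:wick} with $X_{n,0}=\sqrt{n!}\,u$, and put $W(u)=\sum_{j+l=n}L(X_{j,l})$. This operator and its adjoint map $\DD$ into $\DD$, and they grow polynomially with the particle number. Expanding $e^{i\phi'(f)}$ in its power series, we see that the closure of $W(u)$ is affiliated with $\F(W_R)'$. We have
\begin{equation}\label{eq:W}
 W(u)=Z^\dagger(u)+Z(J\La u)+W_{\rm mid}(u),\qquad Z^\dagger(u)\Psi_r=\tbinom{n+r}r^{1/2}P(u\ot\Psi_r),
\end{equation}
where $Z$ is the adjoint of $Z^\dagger$, and $W_{\rm mid}$ collects the terms with $0<l<n$. On states with at most $2n$ particles, $W_{\rm mid}(u)$ and its adjoint are bounded by $C^n\eps(u)$, where
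\[
 \eps(u)=\max_{0<l<n}\|(1_{n-l}\ot\La)u\| .
\]
Also, $W(U(x)u)=U(x)W(u)U(x)^*$ whenever $x\in W_L$.

\section{Modular nuclearity}

In this section we assume \eqref{eq:growth}. Put $H_0=\sum_j\cosh\te_j\le H$. Let $\EE_n\subset\Hil_n$ be the Hilbert space with norm
\[
 \|\Phi\|_\EE^2=\sum_{j=0}^n\|(\La^{-1/4}\ot\La^{1/4})_j\,\Phi\|^2\ \ge\ \|\Phi\|^2,
\]
where the $j$-th term shifts the first $j$ variables by $-i\pi/4$ and the others by $i\pi/4$. On $\EE_n$ we have $\|e^{-tH_0}\|\le e^{-tn/\sqrt2}$ for $t\ge0$.

Every $\Phi\in\EE_n$ is a smooth function. To see this, note that the Fourier transform of $\Phi$ decays exponentially wherever one of the forms $\sum_{i>j}\kappa_i-\sum_{i\le j}\kappa_i$ in the dual variables is positive (with a suitable sign convention). So $\sum_i\kappa_i=0$ and $\kappa_n\le0$ on the wave front set of $\Phi$. This set is permutation invariant, since $\Phi$ is $S$-symmetric and $S$ is smooth and invertible. Hence it is empty.

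\begin{proposition}\label{prop:sampling}
The map $e^{-H_0}:\EE_n\to\Hil_n$ has trace norm at most $C^n$.
\end{proposition}
\begin{proof}
Put $\vartheta(\te)=\delta(\te)+\kappa\te$. The functions $e^{i\vartheta}$ and $e^{i\vartheta}S^{-1}=\pm e^{i\kappa\te}\operatorname{adj}S$ are bounded and analytic on the physical strip. We fix $\kappa>0$ so large that both have norm at most $1$ on $\Rl+i\pi/2$. For a number $R\ge n$ define $B:\Rl^n\to\Rl^n$ by
\[
 B_j(\te)=4R\,\te_j+\sum_i\vartheta(\te_j-\te_i).
\]
This map commutes with permutations and has positive definite Jacobian. Looking at an index $j$ where $|\te_j-\te_j'|$ is maximal, we find
\begin{equation}\label{eq:lip}
 4R\,\|\te-\te'\|_\infty\le\|B(\te)-B(\te')\|_\infty .
\end{equation}
In particular $B$ is a diffeomorphism.

\emph{Step 1: Fourier coefficients.} We claim that for $m\in\Zl^n$,
\begin{equation}\label{eq:fourier}
 \Big|\int\|\Phi(\te)\|^2e^{im\cdot B(\te)}\,d\te\Big|\le e^{-\pi R|m|_1}\|\Phi\|_\EE^2 .
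\end{equation}
By symmetry we may assume $m_1\le\dots\le m_j\le0<m_{j+1}\le\dots\le m_n$. Write $\te=(\te_-,\te_+)$ accordingly. Then $\Phi(\te_-,\te_+)=\mathbf S\,\Phi(\te_+,\te_-)$, where $\mathbf S$ contains one factor $S(\te_{i'}-\te_i)$ for each pair $i\le j<i'$. The integrand is thus
\[
 \big(\Phi(\te_+,\te_-),\ \mathbf S^{-1}e^{im\cdot B}\,\Phi(\te_-,\te_+)\big),\qquad
 m\cdot B=4R\,m\cdot\te+\sum_{i<i'}(m_{i'}-m_i)\,\vartheta(\te_{i'}-\te_i).
\]
Since $m_{i'}-m_i\ge1$ for $i\le j<i'$, each factor $S^{-1}$ comes with a factor $e^{i\vartheta}$. We may therefore shift $\te_\pm$ to $\te_\pm\pm i\pi/4$, where the multiplier has norm at most $e^{-\pi R|m|_1}$. The two wave functions become the terms $n-j$ and $j$ of the $\EE$-norm. This proves \eqref{eq:fourier}.

\emph{Step 2: sampling.} Let $\te_I(y)=B^{-1}(y+2\pi I)$ for $I\in\Zl^n$, and
\[
 p_\Phi(y)=(2\pi)^n\sum_I\frac{\|\Phi(\te_I(y))\|^2}{\det B'(\te_I(y))} .
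\]
The integrals in \eqref{eq:fourier} are the Fourier coefficients of this periodic function. As $\sum_{m\ne0}e^{-\pi R|m|_1}=\coth^n(\pi R/2)-1\le2e^{-2R}$, we get
\[
 \big|\,p_\Phi(y)-\|\Phi\|^2\big|\le2e^{-2R}\|\Phi\|_\EE^2\qquad\text{for almost all }y .
\]
Suppose that $\Phi$ vanishes at the finitely many points $\te_I(0)$ with $H_0\le2R$. We apply the inequality to $\Phi$ and to $e^{-H_0}\Phi$, and let $y\to0$ outside a null set. The contribution of those points tends to zero by continuity. At all other points $H_0(\te_I(y))\ge R$ for small $y$, by \eqref{eq:lip}. Hence
\begin{equation}\label{eq:small}
 \|e^{-H_0}\Phi\|^2\le2e^{-2R}\|\Phi\|_\EE^2+e^{-2R}(1+2e^{-2R})\|\Phi\|^2_\EE\le4e^{-2R}\|\Phi\|_\EE^2 .
\end{equation}

\emph{Step 3: counting.} By $S$-symmetry it suffices to impose the vanishing for $I_1\le\dots\le I_n$. To each such $I$ attach the cube $\prod_j(2\pi(I_j+j-1),2\pi(I_j+j))$. These cubes and their images under permutations are pairwise disjoint. By \eqref{eq:lip}, their preimages under $B$ lie in $\{H_0\le10R\}$. So \eqref{eq:small} holds on a subspace of codimension at most
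\[
 \frac{D^n}{n!}\int_{H_0\le10R}\det B'(\te)\,d\te .
\]
By the matrix-forest theorem, $\det B'$ is the sum over all rooted forests on $\{1,\dots,n\}$ of $(4R)^{\#\text{roots}}\prod_{\text{edges}}\vartheta'(\te_i-\te_j)$. Consider a box $\prod_j[q_j,q_j+1]$, $q\in\Zl^n$, which meets $\{H_0\le10R\}$. Then $\sum_je^{|q_j|}\le CR$. We integrate over the box starting from the leaves. By \eqref{eq:growth}, each edge contributes at most $Ce^{|q_i|+|q_j|}$. Summing over all choices of a parent, or of no parent, for each vertex, we bound the integral over the box by
\[
 \prod_j\Big(4R+Ce^{|q_j|}\sum_ie^{|q_i|}\Big)\le(CR)^n\prod_je^{|q_j|}.
\]
The sum of $\prod_je^{|q_j|}$ over these boxes is at most $C^n\big(\sum_{q\in\Zl}e^{|q|}\exp(-\frac nRe^{|q|})\big)^n\le(CR/n)^n$. The codimension is therefore at most $(CR/n)^{2n}$.

Taking $R=qn$, $q=1,2,\dots$, we see that at most $(Cq)^{2n}$ singular values exceed $2e^{-qn}$. All of them are at most $1$, so their sum is at most
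\[
 C^{2n}+\sum_{q\ge1}2e^{-qn}(C(q+1))^{2n}\le (C')^n .\qedhere
\]
\end{proof}

The bound \eqref{eq:Xnorm} controls operator norms of kernels, whereas $\EE_n$ involves their Hilbert--Schmidt norms. An induction on the particle number bridges this gap.

\begin{proposition}\label{prop:nuc}
If \eqref{eq:growth} holds, then $\Xi(0,s)$ is nuclear for all sufficiently large $s$.
\end{proposition}
\begin{proof}
Conjugating with $J$, we have to consider $A\mapsto e^{-sH}\La^{1/2}A\Om$ on $\F(W_L)$. Let $\nu_n$ be the nuclear norm of $e^{-sH_0}\La^{1/2}:\XX_n\to\Hil_n$. By \eqref{eq:Xnorm} it suffices to show $\nu_n\le2^{-n}$ for all $n\ge1$. Assume that this holds for all smaller particle numbers, and let $\|\xi\|_\XX\le1$, $n=j+l$, $0<l<n$.

The forms $\langle\La^av\ot\La^bw,\xi\rangle$ are bounded by $\|v\|\|w\|$ when $(\re a,\re b)$ is $(0,0)$, $(0,1)$ or $(1,1)$. By the three lines theorem they are bounded on the whole triangle. So for $0\le\re z\le1$, the kernels $(\La^{z/2}\ot\La^{(1+z)/2})\xi$ define an analytic family of contractions $Q(z):\overline{\Hil_1^{\ot j}}\to\Hil_l$.

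Contracting the first $j$ variables of $\xi$ with a unit vector gives an element of the unit ball of $\XX_l$, and the same is true for boosts of $\xi$. Hence $e^{-sH_0}Q(z)$ has trace norm at most $\nu_l\le1$ for $\re z=0$. Interpolation between the trace class and the bounded operators, applied to $e^{-(1-z)sH_0}Q(z)$, gives
\begin{equation}\label{eq:HS}
 \|e^{-sH_0/2}Q(\tfrac12)\|_{\rm HS}\le1 .
\end{equation}

Now let $V=\exp(\frac{3is}4\sum_i\sinh\te_i)$ and $\Phi=\La^{1/2}V\xi=e^{-3sH_0/4}\La^{1/2}\xi$. Each factor of $V$ is bounded by $1$ on the physical strip, and by $e^{-(s/2)\cosh\te}$ on $\Rl+3\pi i/4$. Thus \eqref{eq:HS} implies that $V\xi$ lies in the domain of $\La^{1/4}\ot\La^{3/4}$, with image of norm at most $1$. Also $\|\La^{\pm1/4}\Phi\|\le1$. So $\|\Phi\|_\EE\le\sqrt{n+1}$, and Proposition~\ref{prop:sampling} yields
\[
 \nu_n\le\sqrt{n+1}\;C^n\,e^{-(s/4-1)n/\sqrt2}.
\]
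This is at most $2^{-n}$ if $s$ exceeds a constant independent of $n$.
\end{proof}

The passage from nuclearity to cyclicity follows \cite{Mue,L08}. We include it because we have only large distances at our disposal.

\begin{lemma}\label{lem:cyclic}
If $\Xi(0,s)$ is nuclear, then $\Om$ is cyclic for $\F(O)$ whenever $O$ has proper diameter larger than $2s$.
\end{lemma}
\begin{proof}
The algebras $\mathcal M_j=\F(W_R+(0,js))$ are factors, so nuclearity implies the existence of type I factors $\NN_j$ with $\mathcal M_{j+1}\subset\NN_j\subset\mathcal M_j$ (\cite[Thm.~3.3]{BDL}, see \cite[Sec.~2]{BL}). The algebras $\bigvee_j\mathcal M_j$ and $\bigvee_j\mathcal M_j'$ are translation invariant and have $\Om$ as a cyclic vector. They are irreducible by the spectrum condition and the uniqueness of the vacuum. So $\bigcap_j\NN_j=\Cl1$ and $\bigvee_j\NN_j=\mathcal B(\Hil)$.

Since $\NN_i$ is a type I factor, it is therefore generated by the algebras $\NN_i\cap\NN_j'=\bigvee_{i\le l<j}(\NN_l\cap\NN_{l+1}')$, $j>i$. Each $\NN_l\cap\NN_{l+1}'$ lies in $\mathcal M_l\cap\mathcal M_{l+2}'$, the algebra of a double cone of diameter $2s$. The translates of this algebra thus generate $\mathcal B(\Hil)$, and the Reeh--Schlieder argument gives the claim.
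\end{proof}

\section{Resonance clusters}

In this section we fix blocks $a,b$ for which $\delta_{ab}$ is not $O(e^\te)$, and prove that local states are transparent to $\K_b$. We shall bind about $e^\Theta$ slow particles from $\K_b$ to one particle from $\K_a$ with rapidity near $-\Theta$. Each such cluster $u$ gives a wedge-local operator $W(u)$ which is almost a sum of a creator and an annihilator. There are so many clusters that their vacuum correlations across a double cone dominate all other terms.

Let $\VV=(p_a\AAA\ot p_b\AAA)\mathsf F$, with the Hilbert--Schmidt norm. Its elements map $\K_b\ot\K_a$ to $\K_a\ot\K_b$. We call $Q\in\VV$ an \emph{intertwiner at} $x\in\Rl$ if
\begin{equation}\label{eq:int}
 S_1(t)S_2(t+x)Q_1=Q_2S_1(t+x)S_2(t),\qquad t\in\Rl .
\end{equation}
An example is $S_{ab}(x)=R_{ab}(x)\mathsf F$.

\begin{lemma}\label{lem:marginal}
There is $c>0$ such that every intertwiner $Q$, at any $x$, satisfies $\tr_2QQ^*\ge c\|Q\|^2p_a$ and $\tr_2Q^*Q\ge c\|Q\|^2p_b$, where $\tr_2$ is the trace over the second factor.
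\end{lemma}
\begin{proof}
Let $E=QQ^*$ and $w=\tr_2E\in p_a\AAA$. By \eqref{eq:int}, $S_1(t)S_2(t+x)$ conjugates $E\ot1$ into $1\ot E$. Since $E\le D\,w\ot1$, taking the trace over the third factor gives
\[
 1\ot w\le D^2R(t)(1\ot w)R(t)^*,\qquad t\in\Rl .
\]
The positive $w\in p_a\AAA$ of trace one which satisfy these inequalities form a compact set. For any of them, $\K\ot\ker w$ is invariant under all $R(t)$. The projection onto $\ker w$ is then central in $\AAA$, so $w$ is invertible on $\K_a$. Compactness gives the first bound, and the second is proved in the same way.
\end{proof}

\begin{lemma}\label{lem:g}
There is a sequence of values $\Theta\to\infty$ with the following property, where $k=\lceil e^\Theta\rceil$. There are integers $N\le k^2$ with $N/k\to\infty$, and orthonormal functions $g_1,\dots,g_N\in L^2(\Rl;\VV)$, such that:
\begin{enumerate}
\item[i)] $g_i(x)$ is an intertwiner at $x$, for all real $x$.
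\item[ii)] $g_i(x)$ extends continuously to $0\le\im x\le\pi$, and $S(-x)g_i(x)$ to $-\pi\le\im x\le0$, analytically in the interior.
\item[iii)] These extensions are bounded by $|x-\Theta|^{-N}$ for $|x-\Theta|\ge3$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: many zeros.} Let $\beta$ run through the zeros of $d=\det R_{ab}$ in the physical strip, with multiplicity. The Riesz decomposition writes $-\log|d|$ as a sum of Green functions and a non-negative harmonic function. It gives the Blaschke condition $\sum\sin(\im\beta)\,e^{-|\re\beta|}<\infty$, and
\[
 \delta_{ab}'(\te)=\sum_\beta\frac{\sin\im\beta}{\cosh(\te-\re\beta)-\cos\im\beta}+O(e^{|\te|}).
\]
The last term is the normal derivative of the harmonic function, which vanishes on $\Rl$; it is estimated by the Poisson representation. The zeros with $|\beta-\te|\ge1/20$ contribute $O(e^{|\te|})$ in total, and each term of the sum has integral at most $2\pi$. Our assumption therefore gives a sequence $\Theta\to\infty$ for which the number $n_\Theta$ of zeros with $|\beta-\Theta|\le1/10$ satisfies $n_\Theta/k\to\infty$.

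We call these zeros \emph{selected}. For them $\sum\im\beta\le Ck$. At the reflected point $\bar\beta$, the function $S_{ab}$ has a pole whose order lies between $D^{-2}$ times the multiplicity of $\beta$ and this multiplicity.

\emph{Step 2: a frame of intertwiners.} By analyticity, \eqref{eq:int} is equivalent to the same equation for $t=\tau+(i\pi-x)/2$, $\tau\in\Rl$. In this form it is a linear system for $Q$ whose coefficients are bounded and continuous for $|\im x|\le\pi$, and analytic inside. Choose a non-zero minor $m(x)$ of maximal size, and let $\Pi:\VV\to\Cl^r$, $r\le D^4$, pick out the corresponding free coordinates. Cramer's rule gives a bounded analytic function $G(x):\Cl^r\to\VV$, with values in the solution space, such that
\[
 \Pi G=m\cdot1,\qquad m\,S_{ab}=G\,\Pi S_{ab}.
\]
Neither $m$ nor $G$ depends on $\Theta$. Let $p$ be the monic polynomial formed from the zeros of $m$ in $|x-\Theta|\le2$. The Riesz decomposition of $\log|m|$ on the double strip and Harnack's inequality give
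\begin{equation}\label{eq:m}
 \deg p\le Ck,\qquad |m(x)|\ge e^{-Ck}|p(x)|\quad\text{for }x\in[\Theta-1,\Theta+1].
\end{equation}

\emph{Step 3: the functions.} For a scalar polynomial $h$, let $f$ be the sum of the principal parts of $h\,\Pi S_{ab}$ at the reflected selected zeros. These rational functions $f$ form a space of dimension at least $n_\Theta/D^2-\deg p$. Each $g=Gf$ satisfies i). It also satisfies ii): the poles of $f$ lie below the real axis, and near each of them $g$ differs from $hmS_{ab}$ by an analytic function.

Put $N=\min(\lfloor n_\Theta/(4D^6)\rfloor,k^2)$, and require $pf=O(|x|^{-N})$ at infinity. These are at most $D^4(N+\deg p)$ linear conditions, so a space of dimension at least $N$ remains when $\Theta$ is large.

Let $B(x)=\prod(x-\beta)/(x-\bar\beta)$, the product over the selected zeros. Then $pf$ lies in the Hardy space of the upper half-plane, and $pf/B$ in that of the lower one. Moreover $|B(x)|\le e^{Ck}$ for $|x-\Theta|\ge1/5$. So the $L^2$-norm of $pf$ on the annulus $1/5\le|x-\Theta|\le2/5$ is at most $e^{Ck}\|pf\|_{L^2(\Rl)}$. The mean value inequality and the maximum principle for $(x-\Theta)^Npf$ now give
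\[
 |p(x)f(x)|\le e^{Ck}\Big(\frac{0.3}{|x-\Theta|}\Big)^{N}\|pf\|_{L^2(\Rl)},\qquad|x-\Theta|\ge0.3 .
\]
As $N/k\to\infty$, at least half of $\|pf\|^2_{L^2(\Rl)}$ comes from $[\Theta-1,\Theta+1]$. By \eqref{eq:m} and $\Pi g=mf$ it follows that $\|pf\|_{L^2(\Rl)}\le e^{Ck}\|g\|_{L^2(\Rl)}$. Since $|p|\ge1$ for $|x-\Theta|\ge3$, every normalized $g$ in our space satisfies iii) for large $\Theta$.
\end{proof}

From now on $\Theta$ is a large member of this sequence. By iii), the squared $L^2$-norms of $g_i$ outside the \emph{window} $[\Theta-3,\Theta+3]$, of $g_i$ on $\Rl+i\pi$, and of $S(-x)g_i(x)$ on $\Rl-i\pi$ are all at most $3^{-N}$. Put
\[
 M=N^k/k!\ \ge\ (N/k)^k .
\]
We call a quantity \emph{negligible} if, for each $\eps>0$, its modulus is eventually at most $\eps^kM$. This property survives multiplication by $C^k$, and in particular by powers of $N$.

We need to control the effect of $S$-symmetrization. Fix an interval $I$ of length $6$. A family $(f_i)_{i\le N}\subset\Hil_1$ is called \emph{standard} if $\sum_i|\langle f_i,h\rangle|^2\le\|h\|^2$ for all $h$, and $\|f_i\|_{L^2(\Rl\setminus I)}\le1/N$.

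\begin{lemma}\label{lem:sym}
For standard families and $\Psi,\Psi'\in\Hil_1^{\ot j}$,
\begin{equation}\label{eq:exch}
 \Big|\sum_i\langle\Psi\ot f_i,\,T_j(\Psi'\ot f_i')\rangle\Big|\le C\|\Psi\|\|\Psi'\| .
\end{equation}
For $j\le k+1$ standard families, $\sum_{i_1,\dots,i_j}\|P_j(f^1_{i_1}\ot\dots\ot f^j_{i_j})\|^2\le(2N)^j/j!$.
\end{lemma}
\begin{proof}
Restricting the $f_i,f'_i$ to $I$ changes the sum by at most $2\|\Psi\|\|\Psi'\|$. After that, only the values of $S$ on $[-6,6]$ enter, and there its entries have absolutely convergent Fourier expansions. A single Fourier mode contributes a sum over $i$ of scalar products of two vectors: a component of $\Psi$ contracted in the last variable with $f_i'$, and a component of $\Psi'$ contracted with $f_i$, both up to phase factors. The Cauchy--Schwarz inequality and the first property of standard families give \eqref{eq:exch}. The second claim follows by induction from
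\begin{equation}\label{eq:step}
 (j+1)\|P_{j+1}\Phi\|^2=\|\Phi\|^2+j\langle\Phi,T_j\Phi\rangle,\qquad\Phi\in\Hil_j\ot\Hil_1,
\end{equation}
since $Cj\le N$ for large $\Theta$.
\end{proof}

We can now define the clusters. Let $n=k+1$ and $x_j=\te_j-\te_0$. Let $\iota=(i_1,\dots,i_k,e)$, where $e$ runs through a product basis of $\K_b^{\ot k}\ot\K_a$. With $s>0$ fixed, put
\[
 \varphi_\iota(\te_0,\dots,\te_k)=g_{i_1}(x_1)_1\cdots g_{i_k}(x_k)_k\,e,\qquad
 u_\iota=U(0,-s)P_n\big(\chi(\te_0)\varphi_\iota\big),
\]
where $\chi(\te)=\exp(-(\te+\Theta-i\pi/2)^2)$. Let $\varphi^{\rm in}_\iota$ be the restriction of $\varphi_\iota$ to the set where all $x_j$ lie in the window.

Define $G_j$ like $T_j$, with $S$ replaced by one of the $g_i$. Then $\chi\varphi_\iota$ is a word $G_1\cdots G_k$ applied to the function $(\te_1,\dots,\te_k,\te_0)\mapsto\chi(\te_0)e$. Equation \eqref{eq:int} becomes
\begin{equation}\label{eq:braid}
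 T_jT_{j+1}G_j=G_{j+1}T_jT_{j+1}.
\end{equation}

\begin{lemma}\label{lem:cluster}
We have $u_\iota\in\XX_n$ and $\sum_\iota(\|u_\iota\|^2+\|\La u_\iota\|^2)\le C^kM$. The following quantities are negligible:
\[
 \Big\|\sum_\iota u_\iota\ot Ju_\iota\Big\|,\quad\Big\|\sum_\iota J\La u_\iota\ot\La u_\iota\Big\|,\quad
 \sum_\iota\big\|P_n\big(e^{-(\te_0+\Theta)^2}(\varphi_\iota-\varphi_\iota^{\rm in})\big)\big\|^2,\quad\sum_\iota\eps(u_\iota)^2 .
\]
\end{lemma}
\begin{proof}
The factor $U(0,-s)$ is bounded and analytic on the physical strip and unitary on both of its boundary lines, so we ignore it. Fix $\te_0$ and write out the matrix products in components. Then $\varphi_\iota$ is a sum of at most $C^k$ product functions. The $j$-th factor of each is a basis vector times an entry of $g_{i_j}(\te_j-\te_0)$. As $i_j$ varies, these factors form a standard family, and they remain one after multiplication by any function of modulus at most $1$.

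Lemma~\ref{lem:sym} and $P_n=P_n(1\ot P_k)$ give $\sum\|u_\iota\|^2\le C^kM$. The product form also shows that $\rho=\sum|u_\iota\rangle\langle u_\iota|$ has norm at most $C^k$. So the first quantity, which equals $\|\rho\|_{\rm HS}$, is at most $C^kM^{1/2}$ and hence negligible. The vectors $\La u_\iota$ differ only in the factor $\chi$, and obey the same bounds. In each term of $\varphi_\iota-\varphi_\iota^{\rm in}$, some factor is restricted to the complement of the window. That family is still standard after multiplication by $3^{N/2}/N$, so the third quantity is at most $C^kN^23^{-N}M$.

It remains to estimate $(1_{n-l}\ot\La)u_\iota$ for $0<l<n$. The projection $P_n$ is an average of operators $(P_{n-l}\ot P_l)D_n(\pi)$, with one permutation $\pi$ for each choice of the $l$ particles which end up in the last block. Call a slow particle \emph{separated} if it ends up in the block not containing particle $0$. Let $q\ge1$ be the number of separated particles.

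Suppose first that $0$ is in the first block. We move the separated particles to the right. This produces at most $qk$ factors $S(\te_j-\te_i)$, with $j$ separated and $i$ not. Applying $1\ot\La$ shifts these arguments, and the $x_j$ of the separated particles, by $+i\pi$.

Suppose now that $0$ is in the last block. We move the separated particles $j$ to the very front, in increasing order of $j$, by applying $T_1\cdots T_j$. By \eqref{eq:braid} and the braid relation, $T_1\cdots T_j$ passes through all $G_i$ and $T_i$ with $i<j$, raising their indices by one, until it meets $G_j$. The product $T_jG_j$ is multiplication by $S(-x_j)g_{i_j}(x_j)$. In the resulting word each separated particle $j$ thus carries this factor, together with factors $S(\te_i-\te_j)$ for the slow particles $i<j$. Each other slow particle still carries its factor $g$. Applying $1\ot\La$ shifts $x_j$ by $-i\pi$ for separated $j$, leaves the other $x_i$ unchanged, and shifts the arguments of $S$ by $0$ or $+i\pi$.

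In both cases all factors are analytic along the shift, with locally uniform $L^2$-bounds. Afterwards each separated particle carries a function of squared norm at most $3^{-N}$. Fix $\te_0$ and the separated rapidities, and expand in components. We obtain at most $C^{qk}$ terms. Each is a product of standard families in the other $k-q$ slow variables, which are symmetrized. Lemma~\ref{lem:sym} bounds the sum over $\iota$ of the squared norms by
\[
 C^{qk}\,(N3^{-N})^q\,\frac{(2N)^{k-q}}{(k-q)!}\le\big(C^kN3^{-N}\big)^q\,2^kM .
\]
This is negligible, uniformly in $q\ge1$, because $N/k\to\infty$.
\end{proof}

\begin{proposition}\label{prop:transp}
If $\delta_{ab}(\te)$ is not $O(e^\te)$, then $A\Om$ is transparent to $\K_b$ for every double cone $O$ and every $A\in\F(O)$.
\end{proposition}
\begin{proof}
After a translation we may assume $O\subset W_R$, and we choose $s$ with $O\subset W_L+(0,s)$. Fix $l\ge1$ and put
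\[
 \xi=(A\Om)_l,\qquad\zeta=\La^{-1/2}\xi,\qquad\Psi=\La^{-1}\xi,\qquad \dft(y)=\TT(y\ot\zeta)-\zeta\ot y .
\]
Constants may now depend on $A$, $l$ and $s$. We write $\approx$ for equality up to negligible terms.

\emph{Step 1: the clusters do not scatter off $\zeta$.} The operators $W_\iota=W(u_\iota)$ and $JW_\iota J$ are localized in the two wedges with tips $(0,\mp s)$, so they commute with $\F(O)$. Hence $X=\sum_\iota JW_\iota J\,W_\iota$ satisfies
\begin{equation}\label{eq:comm}
 \langle A\Om,X\Psi\rangle=\langle AX^*\Om,\Psi\rangle .
\end{equation}
Insert \eqref{eq:W}. By Lemma~\ref{lem:cluster} and the Cauchy--Schwarz inequality, all terms containing $W_{\rm mid}$ are negligible. So are the terms which create two clusters, by the first two bounds of that lemma. As $n>l$, a cluster annihilator vanishes on $\Psi$ and on $\Om$. With $y_\iota=\La^{1/2}u_\iota$, the right hand side of \eqref{eq:comm} is therefore $\approx\sum_\iota\|y_\iota\|^2\|\zeta\|^2$. The left hand side is
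\[
 \approx\sum_\iota\binom{n+l}l\big\langle\xi\ot\La u_\iota,P(u_\iota\ot\Psi)\big\rangle
 =\sum_\iota\sum_{r=0}^l\binom nr\binom lr\big\langle\xi\ot\La u_\iota,D_{n+l}(\pi_r)(u_\iota\ot\Psi)\big\rangle .
\]
Here $\pi_r$ exchanges the last $n-r$ variables $\mu$ of $u_\iota$ with the first $l-r$ variables $\eta$ of $\Psi$. It produces at most $nl$ factors $S(\mu_j-\eta_i)$.

For $r\ge1$ we shift $\mu$ by $i\pi$. This turns $u_\iota$ into $(1_r\ot\La)u_\iota$, and the vector $\La u_\iota$ in the bra into $(1_{n-r}\ot\La)u_\iota$. The term is thus bounded by $C^n\eps(u_\iota)^2$, and its sum over $\iota$ is negligible. For $r=0$ we shift all variables by $i\pi/2$ and obtain $\langle\zeta\ot y_\iota,\TT(y_\iota\ot\zeta)\rangle$. Taking real parts in \eqref{eq:comm}, and using that $\TT$ is unitary, we get
\[
 \sum_\iota\|\dft(y_\iota)\|^2\approx0,\qquad y_\iota=e^{-sH}P_n\big(e^{-(\te_0+\Theta)^2}\varphi_\iota\big).
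\]

The bounded linear map $\dft$ intertwines $e^{-sH}$, the action $D_n$, and multiplication by functions of the cluster rapidities. By Lemma~\ref{lem:cluster} we may replace $\varphi_\iota$ by $\varphi_\iota^{\rm in}$, on whose support $\te_0$ is the smallest rapidity. We then restrict to $|\te_0+\Theta|\le1$. There $H\le Ck$, so removing the weights costs a factor $C^k$. Finally, the $n$ terms arising from the symmetrization of particle $0$ have disjoint supports. We conclude that
\begin{equation}\label{eq:def}
 \sum_\iota\|\dft(\psi_\iota)\|^2\approx0,\qquad\psi_\iota=1_{|\te_0+\Theta|\le1}\,(1\ot P_k)\varphi^{\rm in}_\iota .
\end{equation}

\emph{Step 2: adding one particle.} Everything above applies equally to clusters with $k+1$ slow particles, built from the same $g_i$. Let $e_\alpha$ be the basis of $\K_b$ and $h_\alpha=1_{[-4,4]}\,e_\alpha$. Let $G^i$ be formed with the restriction of $g_i$ to the window. The larger clusters are $\psi_{i\alpha\iota}=P_{k+1}G^i_1(h_\alpha\ot\psi_\iota)$, where $P_{k+1}$ acts on the slow variables. By \eqref{eq:braid},
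\[
 \dft(\psi_{i\alpha\iota})=P_{k+1}G^i_{l+1}\big(\dft(h_\alpha)\ot\psi_\iota\big)+P_{k+1}G^i_{l+1}(\TT_{1,l}\ot1)\big(h_\alpha\ot\dft(\psi_\iota)\big).
\]
The last vector has norm at most $\|\dft(\psi_\iota)\|$, since $\TT_{1,l}$ is pointwise unitary and $\|g_i\|=1$. Using \eqref{eq:def} for $k$ and for $k+1$, we obtain
\begin{equation}\label{eq:Sigma}
 \Sigma:=\sum_{i,\alpha,\iota}\big\|P_{k+1}G^i_{l+1}\big(\dft(h_\alpha)\ot\psi_\iota\big)\big\|^2\approx0 .
\end{equation}

\emph{Step 3: a lower bound for $\Sigma$.} Fix $\te_0$ and build up the matrix product from the left, keeping the input index in $\K_a$ open. All norms are Hilbert--Schmidt norms with respect to this index, and all $g_i$ are restricted to the window. Put $Y(\te)=\sum_\alpha\int\|\dft(h_\alpha)(\eta,\te)\|^2d\eta$, a function which does not depend on $\Theta$.

The first factors are the maps $g_i(x_1)(\dft(h_\alpha)(\cdot,\te_1)\ot\,\cdot\,)$. By the second bound of Lemma~\ref{lem:marginal}, the sum of their squared norms is at least
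\[
 c\int_{\Theta-3}^{\Theta+3}Y(\te_0+x)\sum_i\|g_i(x)\|^2\,dx .
\]
Given a partial product $Q$, already symmetrized in its $j$ slow variables, the next ones are $P_{j+1}\Phi_{i\alpha}$, where $\Phi_{i\alpha}=(Q\ot1)\,g_i(x_{j+1})(e_\alpha\ot\,\cdot\,)$. The first bound of Lemma~\ref{lem:marginal} gives $\sum\|\Phi_{i\alpha}\|^2\ge\frac12cN\|Q\|^2$. Applying \eqref{eq:exch} to components gives $|\sum\langle\Phi_{i\alpha},T_j\Phi_{i\alpha}\rangle|\le C\|Q\|^2$. Since $j\le k$ and $N/k\to\infty$, \eqref{eq:step} implies
\[
 \sum_{i,\alpha}\|P_{j+1}\Phi_{i\alpha}\|^2\ge\frac{cN}{4(j+1)}\|Q\|^2 .
\]
Iterating this and integrating over $\te_0$, we arrive at
\[
 \Sigma\ge\frac{(cN/4)^{k+1}}{(k+1)!}\ \min_{|t|\le3}\int_{t-1}^{t+1}Y(\te)\,d\te .
\]
This is compatible with \eqref{eq:Sigma} only if the minimum vanishes. So $\zeta$ satisfies \eqref{eq:transp} for $e\in\K_b$ and $\te$ in an interval, and by analyticity for all $\te$. The transparent vectors form a closed boost invariant subspace, so $\xi=\La^{1/2}\zeta$ is transparent as well.
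\end{proof}

\section{Local states and reconstruction of the S-matrix}

Transparency to one block restricts the particle content of a state.

\begin{lemma}\label{lem:content}
A vector which is transparent to $\K_b$ contains no particles from blocks interacting with $b$.
\end{lemma}
\begin{proof}
Let $r_{ee'}(\te)\in\AAA$ be the matrix elements of $R(\te)$ in the second factor between vectors $e,e'\in\K_b$, and let $\mathfrak B\subset\AAA$ be the unital $*$-algebra which they generate. Let $\K^0$ be the sum of those $\mathfrak B$-irreducible subspaces $\K'$ for which $R$ is constant on $\K'\ot\K_b$. Its projection $p_0$ commutes with $\mathfrak B$, and it lies in $\mathfrak B$ because $\K^0$ is invariant under $\mathfrak B'$.

We first prove the following claim. Given operators $u_{ee'}(\te)$ on a finite-dimensional space $\mathcal W$, there are only countably many $t\in\Rl$ for which
\begin{equation}\label{eq:claim}
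 (r_{ee'}(\te-t)\ot1)v=(1\ot u_{ee'}(\te))v\qquad\text{for all }\te,e,e'
\end{equation}
has a non-zero solution $v\in(\K^0)^\perp\ot\mathcal W$. Suppose otherwise. Then for some irreducible $\K'\subset(\K^0)^\perp$ there are solutions in $\K'\ot\mathcal W$ for uncountably many $t$. The family $r(\cdot-t)$ is irreducible on $\K'$ even without its adjoints, as $R$ is unitary. A solution therefore embeds the transposed family into the family $u$. The latter has only finitely many inequivalent irreducible subrepresentations. So the determinant of $R$ on $\K'\ot\K_b$ has uncountably many periods, and is constant. Lemma~\ref{lem:det} gives $\K'\subset\K^0$, a contradiction.

Now consider $v=((1-p_0)\ot1)R(-t)(p_0\ot1)$. With the third factor restricted to $\K_b$, the Yang--Baxter equation gives
\[
 R_{13}(\te-t)\,v=R_{23}(\te)^{-1}\,v\,R_{13}(0)R_{23}(\te).
\]
This has the form \eqref{eq:claim}, with $\mathcal W=(\K^0)^*\ot\mathcal B(\K)$. So $v=0$ for all but countably many $t$, and by continuity for all $t$. Thus $p_0$ is central in $\AAA$, and $\K^0$ is the sum of the blocks not interacting with $b$.

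Finally, let $\xi_l$ satisfy \eqref{eq:transp} for $e\in\K_b$. Fix $\eta_2,\dots,\eta_l$ and bring the corresponding factors to the right hand side. We get \eqref{eq:claim} for $t=\eta_1$ and $v=((1-p_0)\ot1)\xi_l(\eta)$. Hence $v=0$ almost everywhere. By $S$-symmetry the same holds in every tensor factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
\emph{Local states are transparent.} Let $A\in\F(O)$ and $\xi=A\Om$. By Proposition~\ref{prop:transp}, $\xi$ is transparent to at least one block in each wild component. Suppose that it is transparent to $\K_b$ and that $a$ interacts with $b$. By Lemma~\ref{lem:content}, $\xi$ contains no particles from $\K_a+\K_{\bar a}$.

Let $f$ be a test function with values in $\K_a$, supported to the left of $O$. Then $Af^+=\phi(f)\xi=\zd(f^+)\xi$, componentwise in the particle number. By density $Ah=\zd(h)\xi$ for all $h\in L^2(\Rl)\ot\K_a$. Using $\phi'$ to the right of $O$, we get $Ah=\zd(h)'\xi$ in the same way. So $P$ annihilates $\TT(h\ot\xi_l)-\xi_l\ot h$. This vector lies in $\Hil_l\ot\Hil_1$, and only its last particle belongs to $\K_a$. On such vectors $P$ is injective, so $\xi$ is transparent to $\K_a$. Transparency thus spreads through each wild component, and $\xi\in\Hil_{\rm loc}$.

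\emph{Transparent states are local.} Let $\Hil^{\rm t},\Hil^{\rm w}\subset\Hil$ be the Fock spaces over $\K_{\rm t},\K_{\rm w}$. Lemma~\ref{lem:content} gives $\Hil_{\rm loc}\subset\Hil^{\rm t}$, so we may assume $\K_{\rm t}\ne0$. The restriction of $S$ to $\K_{\rm t}\ot\K_{\rm t}$ is an S-matrix satisfying \eqref{eq:growth}. By Proposition~\ref{prop:nuc} and Lemma~\ref{lem:cyclic}, its algebra $\F^{\rm t}(O)$ has $\Om$ as a cyclic vector in $\Hil^{\rm t}$ for large $O=(W_L+x)\cap(W_R+y)$. If $\K_{\rm w}=0$ we are done. Otherwise we show that the projection onto $\Hil_{\rm loc}$ maps $\F^{\rm t}(O)\Om$ into $\F(O)\Om$.

The formula $\Psi_j\ot\Phi_l\mapsto\binom{j+l}j^{1/2}P(\Psi_j\ot\Phi_l)$ defines unitaries $\Upsilon:\Hil^{\rm t}\ot\Hil^{\rm w}\to\Hil$ and $\Upsilon':\Hil^{\rm w}\ot\Hil^{\rm t}\to\Hil$, and $\Upsilon=\Upsilon'\TT$. For $\K_{\rm t}$-valued test functions, $\Upsilon$ carries $\phi(f)\ot1$ to $\phi(f)$, and $\Upsilon'$ carries $1\ot\phi'(f)$ to $\phi'(f)$. So for $A\in\F^{\rm t}(O)$,
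\[
 \Upsilon(A\ot1)\Upsilon^*\in\F(W_L+x),\qquad\Upsilon'(1\ot A)\Upsilon'^*\in\F(W_R+y).
\]
Tame and wild blocks do not interact. Hence the exchange with a single wild particle is given by a rapidity independent unitary $\mathbf t:\Hil^{\rm t}\ot\K_{\rm w}\to\K_{\rm w}\ot\Hil^{\rm t}$. If $\mathbf t(A\ot1)=(1\ot A)\mathbf t$, then also $\TT(A\ot1)=(1\ot A)\TT$. The two operators above then coincide, and give an element of $\F(O)$ which maps $\Om$ to $A\Om$.

Let $\alpha(A)$ and $\alpha'(A)$ be the normalized partial traces over $\K_{\rm w}$ of $\mathbf t(A\ot1)\mathbf t^*$ and $\mathbf t^*(1\ot A)\mathbf t$. For $A\in\F^{\rm t}(W_L+x)$, locality implies that $\TT(A\ot1)\TT^*$ commutes with $1\ot\F^{\rm t}(W_R+x)$. By wedge duality, $\alpha$ thus preserves $\F^{\rm t}(W_L+x)$. Likewise $\alpha'$ preserves $\F^{\rm t}(W_R+y)$.

On the block $A_{j,l}$, both maps act only on the finite-dimensional factor $\operatorname{Hom}(\K_{\rm t}^{\ot l},\K_{\rm t}^{\ot j})$. There they equal $\mathsf j_2^*\mathsf j_1$ and $\mathsf j_1^*\mathsf j_2$, where $\mathsf j_1X=\mathbf t(X\ot1)\mathbf t^*$ and $\mathsf j_2X=1\ot X$ are isometries for suitably normalized Hilbert--Schmidt norms. The Ces\`aro means of the powers of both maps therefore converge to the orthogonal projection onto $\{\mathsf j_1X=\mathsf j_2X\}$.

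For $A\in\F^{\rm t}(O)$, the two bounded sequences of means thus have a common weak limit $\hat A\in\F^{\rm t}(O)$, with $\mathbf t(\hat A\ot1)=(1\ot\hat A)\mathbf t$. The blocks with $l=0$ show that $\hat A\Om$ is the projection of $A\Om$ onto $\Hil_{\rm loc}$. This proves $\overline{\F(O)\Om}=\Hil_{\rm loc}$.

\emph{The three cases.} Case 1) is clear. Case 3) follows from $\Hil_{\rm loc}\subset\Hil^{\rm t}$, since $\Om$ is separating for $\F(O)$. In case 2) the same inclusion gives $\Hil_{\rm loc}\ne\Hil$. Let $\omega=\sum e\ot\Gamma e$, summed over an orthonormal basis of $\K_{\rm t}$. As $R$ is constant between $\K_{\rm t}$ and $\K_{\rm w}$, unitarity and \eqref{eq:crossR} give $\mathbf t(\omega\ot e')=e'\ot\omega$ for $e'\in\K_{\rm w}$. So $P_2(f\omega)$ is a non-zero element of $\Hil_{\rm loc}$ for any non-zero $f\in L^2(\Rl^2)$ supported in $\te_1<\te_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
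Proposition~\ref{prop:nuc} gives i)$\Rightarrow$ii). By boost covariance we may take $x=(0,s)$ in ii), so Lemma~\ref{lem:cyclic} gives ii)$\Rightarrow$iii). If i) fails, then $\K_{\rm w}\ne0$, and iii) fails by Theorem~\ref{thm:loc}. Finally, \cite[Prop.~5.2, Thm.~5.3]{LS} state that under hypothesis iii) the Haag--Ruelle scattering states are total in $\Hil$, and that the scattering operator is the factorizing S-matrix built from $S$.
\end{proof}

\section{Examples of S-matrices}

If $S$ is regular, Cauchy's estimate shows that $S'$ is bounded on $\Rl$, so $\delta(\te)=O(\te)$. Theorem~\ref{thm:main} thus applies to all regular S-matrices, including those of the $O(N)$ $\sigma$-models \cite[Sec.~6, 7]{LS}, without the intertwiner property of \cite{AL}.

Multiplying any $S\in\SF$ by $e^{i\lambda\sinh\te}$, $\lambda>0$, adds $D^2\lambda\sinh\te$ to $\delta$. This $T\bar T$-type deformation preserves \eqref{eq:growth}. Applied to a regular S-matrix, it gives a non-regular one with exactly the critical growth, which still belongs to a local and asymptotically complete theory.

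To go beyond the critical growth, put $w_j=\sinh(j+ij^{-3})$ and
\[
 \sigma(\te)=\prod_{j\ge j_0}\left(\frac{|w_j|^2+2i\,\im w_j\,\sinh\te-\sinh^2\te}{|w_j|^2-2i\,\im w_j\,\sinh\te-\sinh^2\te}\right)^{\lceil je^j\rceil},\qquad j_0\ge1 .
\]
The product converges locally uniformly on the closed strip and defines a scalar S-matrix. Its phase increases by at least a constant times $je^j$ on $[j-1,j+1]$. For every $S\in\SF$, the S-matrix $\sigma S$ therefore has $\K_{\rm t}=0$, and all its double cone algebras are trivial. As $j_0\to\infty$, $\sigma S$ converges to $S$ locally uniformly. So S-matrices without any local observables are dense in $\SF$ in this topology.

Scenario 2) is realized by the diagonal S-matrix for two neutral species with amplitudes $\sigma_{11}=\sigma_{12}=\sigma_{21}=-1$ and $\sigma_{22}=\sigma$. Here the first species is tame and the second is wild. The space $\Hil_{\rm loc}$ consists of the states containing an even number of particles of the first species and none of the second.

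\section{Conclusions}

The hypothesis in the inverse scattering theorem of \cite{LS} is equivalent to a growth condition on a single scalar function, the phase of $\det S$. Modular nuclearity at large distances, introduced as a sufficient criterion, turns out to be necessary as well in this class of models. When it fails, the local states can still be read off from $S$.

Two limitations should be kept in mind. Our positive results concern double cones above a size depending on $S$, and we have not determined the optimal size. Our negative results concern the nets constructed in \cite{LS}. Excluding every local theory with such an S-matrix would in addition require a uniqueness theorem for the inverse scattering problem.

\end{document}
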